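# Two Is the Threshold for Discretizing the Art Gallery Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The art gallery problem asks for a smallest set of points that together see a given polygon. Practical solvers discretize the problem and then solve integer programs. Since the problem is ∃ℝ-complete, no discretization of polynomial size can be exact on all inputs unless NP = ∃ℝ. We determine how close one can come.

Every polygon, with or without holes, has a guard set of at most twice the optimal size that can be described and verified in polynomial time. One integer program therefore gives a 2-approximation, without any stability or general position assumption. Conversely, for every $\varepsilon>0$, it is ∃ℝ-hard to approximate the optimum within $2-\varepsilon$ in polygons with holes.

For simple polygons, we show that the worst-case ratio between rational and real guard sets is exactly 2; the previous lower bound was 3/2. We also show that approximation within some constant factor is ∃ℝ-hard there.

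## 1 Introduction

Many NP-hard problems are solved routinely, because they can be handed to an integer programming solver. For the art gallery problem, this step is itself the difficulty. Guards range over a continuum, and it is unclear which positions the solver should be offered.

Two points of a closed polygon $P$ *see* each other if the segment between them lies in $P$. A *guard set* is a set of points that together see all of $P$. We write $\mathrm{opt}(P)$ for the size of a smallest guard set, and $\mathrm{opt}_{\mathbb Q}(P)$ for the minimum over guard sets with rational coordinates. All polygons have rational vertices.

**Motivation.** Successful implementations generate candidate positions and solve a sequence of integer programs [5, 16]. Hengeveld and Miltzow [11] gave this approach a guarantee. For *vision-stable* simple polygons, polynomial preprocessing and a single integer program yield an optimal solution. Some assumption is needed for this, because the problem is complete for ∃ℝ, the class of problems that reduce to deciding whether a polynomial system has a real solution [2, 14].

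We ask what the approach can guarantee on *all* polygons. NP-hardness of approximation [8] says nothing about this question, since the solver may be used on NP-hard problems. What matters is the approximation factor at which the problem stops being ∃ℝ-hard.

**Related work.** Bonnet and Miltzow [4] showed that a fine grid contains a constant-factor approximation in simple polygons, under a general position assumption. Elbassioni [9] gave a bicriteria approximation algorithm. Abrahamsen, Adamaszek and Miltzow [1] found a polygon with $\mathrm{opt}_{\mathbb Q}/\mathrm{opt}=4/3$, and Meijer and Miltzow [12] raised this ratio to $3/2$.

Stade [15] recently proved a PCP theorem for ∃ℝ, with a small unspecified gap. Dorfer, Hahn, Kirn, Miltzow and Vogtenhuber [7] transferred small gaps to collinearity and order type problems. We know of no earlier ∃ℝ-hardness of approximation for the art gallery problem.

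**Contribution.** We show that for polygons with holes the transition happens exactly at the factor 2. We also prove two results for simple polygons.

**Discretization.** The upper bound needs no assumption on the polygon.

**Theorem 1 (Discretization).** *Every polygon $P$, with or without holes, is guarded by at most $2\,\mathrm{opt}(P)$ rational points that have a description of polynomial length. Given such a description, one can verify in polynomial time that the points guard $P$. Hence a 2-approximation can be computed with polynomial preprocessing and one integer program.*

As in [4], we replace each guard by nearby points. The obstacle is that a guard may look through an extremely narrow gap between two vertices. We overcome it with floating-point coordinates, measured from lines spanned by vertices.

**Hardness.** Our main result is that the factor 2 is optimal.

**Theorem 2 (Threshold).** *For every fixed $\varepsilon>0$, the following problem is ∃ℝ-hard. Given a polygon $P$ with holes and an integer $N$, distinguish $\mathrm{opt}(P)\le N$ from $\mathrm{opt}(P)>(2-\varepsilon)N$.*

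Thus no scheme of polynomial-size certificates achieves $2-\varepsilon$ unless NP = ∃ℝ. No polynomial-time algorithm that calls an integer programming solver achieves it unless $\exists\mathbb R\subseteq \mathrm P^{\mathrm{NP}}$.

The proof must force almost every guard to be doubled. So we cannot afford auxiliary guards inside gadgets, and *every* $\varepsilon$-fraction of the guards must already face an unsatisfiable system. We construct such a system using the multidimensional Szemerédi theorem. Its constraints all have one special form, which three guards can enforce on their own.

**Simple polygons.** The factor 2 is also the exact price of rational coordinates.

**Theorem 3 (Irrational Guards).** *For every $N$ there is a simple polygon with $\mathrm{opt}=N$ and $\mathrm{opt}_{\mathbb Q}\ge 2N-O(\sqrt N)$. Hence the supremum of $\mathrm{opt}_{\mathbb Q}/\mathrm{opt}$ is 2, with or without holes.*

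**Theorem 4 (Simple Polygons).** *There is $\varepsilon_0>0$ such that it is ∃ℝ-hard to distinguish $\mathrm{opt}(P)\le N$ from $\mathrm{opt}(P)>(1+\varepsilon_0)N$ for simple polygons.*

**Tools.** An instance of ETR-INV is a list of constraints $x=1$, $xy=1$ and $x+y=z$. We count a constraint as *satisfied* if it holds and its variables lie in $[\frac12,2]$. Theorems 2 and 4 start from the following result.

**Theorem 5 (Stade [15]).** *There is $\gamma>0$ such that it is ∃ℝ-hard to distinguish satisfiable ETR-INV instances from* no-instances, *in which every assignment violates at least a $\gamma$-fraction of the constraints.*

We often choose a parameter "sufficiently small" and write $\ll$. Each such requirement concerns a bounded number of points and is a first-order formula of bounded size. By quantifier elimination [3], a rational number with polynomially many bits suffices.

**Future research.**

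- For simple polygons, we only show that the threshold lies between $1+\varepsilon_0$ and 2. What is its value?
- The exponents in Theorem 1 are written in binary. Does a grid with polynomially many bits also achieve the factor 2?
- Our integer program is not meant to be practical. Can Lemma 6 give a practical solver a guaranteed stopping rule?

## 2 Discretization

In this section, we prove Theorem 1. Scale $P$ so that its $n$ vertices are integral, and let $D\ge1$ bound its diameter. Let $H$ be the set of affine functions $h_{uv}(x)=\det(v-u,x-u)$ for distinct vertices $u,v$. Their zero sets form a line arrangement $\mathcal A$.

A *candidate* is a point of $P$ given by two independent equations
$$h_1(x)=a_12^{-e_1},\qquad h_2(x)=a_22^{-e_2}.$$
Here $h_1,h_2\in H$, and $a_i$ and $e_i\ge0$ are integers written in binary. Every vertex of $\mathcal A$ in $P$ is a candidate.

### 2.1 Two guards replace one

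Let $g\in P$ be a point that is not a vertex of $\mathcal A$. Put $\eta=1/(10D^3)$ and
$$U=\{x:\ |h(x)-h(g)|\le\eta|h(g)|\text{ for all }h\in H\}.$$
The convex set $U$ lies in the same face of $\mathcal A$ as $g$. So it lies in $P$ and contains no vertex of $P$.

Apply Cramer's rule to two sides of a triangle spanned by vertices. Since $|h(g)|\le D^2$, this gives $|x-g|\le2\eta D^3$ for $x\in U$. Thus $U$ has diameter at most $0.4$.

**Lemma 6 (Replacement).** *Let $g_1,g_2\in U$ be such that every line through $g$ and a vertex of $P$ meets the segment $g_1g_2$. If $y\in P$ lies on no line of $\mathcal A$ and sees $g$, then $y$ sees $g_1$ or $g_2$.*

*Proof.* Suppose that $y$ sees neither. Let $x_i$ be the last point of the segment $gg_i$ such that $y$ sees all of $gx_i$. Then the segments $yx_1$ and $yx_2$ contain vertices $u$ and $v$, respectively, in their interiors. Each contains only one vertex, by the choice of $y$.

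First let $u=v$, and let $\ell$ be the line $yu$.

- If $g\notin\ell$, then $\ell$ strictly separates $g$ from $g_1$ and $g_2$. The line $gu$ meets $g_1g_2$ in a point $g'$. The segment $gg'\subseteq U$ must cross $\ell$ at $u$, which is impossible.
- If $g\in\ell$, then $g_1,g_2\notin\ell$, as otherwise $y$ would see one of them. So they lie on opposite sides of $\ell$, and $x_1=x_2=g$. The vertex $u$ then blocks the view of $y$ on both sides of $\ell$. But near $u$, the exterior of $P$ lies on one side of $\ell$ only.

Now let $u\ne v$ and $h=h_{uv}$. Write $x_1=u+a(u-y)$ and $x_2=v+b(v-y)$ with $a,b>0$. Then $h(x_1)=-a\,h(y)$ and $h(x_2)=-b\,h(y)$, where $h(y)\neq 0$. As $x_1,x_2\in U$, we get $|a-b|\le3\eta b$. Since $b|v-y|=|x_2-v|\le D$,
$$|x_1-x_2|=|(1+a)(u-v)+(a-b)(v-y)|\ge1-3\eta D\ge0.7 .$$
This exceeds the diameter of $U$. ∎

**Lemma 7 (Rounding).** *The points $g_1,g_2$ can be chosen as candidates with $|a_i|\le(nD)^{O(1)}$ and $e_i=O(\log(nD/m))$. Here $m\le 1$ is any positive lower bound on the nonzero values $|h(g)|$.*

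*Proof.* Suppose first that no $h\in H$ vanishes at $g$. Choose $h_1,h_2$ to maximize $|\det(\nabla h_1,\nabla h_2)|/|h_1(g)h_2(g)|$, and use the affine coordinates $\xi_i=h_i(x)/h_i(g)-1$. By Cramer's rule and maximality, every $h(x)/h(g)-1$ is a combination of $\xi_1,\xi_2$ with coefficients in $[-1,1]$. So $U$ contains the square $|\xi_1|,|\xi_2|\le\eta/2$.

In these coordinates, some unit vector $d$ makes an angle of at least $\pi/(2n)$ with all lines through $g$ and a vertex. The points $\pm\eta d/4$ lie on opposite sides of each such line, at distance at least $\eta/(4n)$ from it. We may therefore round their coordinates with error $\eta/(8n)$, which gives the required candidates.

Otherwise, $g$ lies on exactly one line $\ell=\{h_1=0\}$ of $\mathcal A$. Among the functions that do not vanish at $g$, let $h_2$ have its zero on $\ell$ closest to $g$. Then $U$ contains all points of $\ell$ with $|\xi_2|\le\eta$. Choose one candidate among them on each side of $g$. ∎

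### 2.2 Correctness

*Proof of Theorem 1.* We begin with verification. Given a finite set $G$, add to $\mathcal A$ all lines through a point of $G$ and a vertex. Each open cell inside $P$ is seen by a given guard entirely or not at all. Each such cell contains the centroid of three vertices of the arrangement. Visibility regions are closed, so $G$ guards $P$ exactly if it sees all those centroids that lie in $P$. This condition is determined by the signs of polynomially many polynomials of bounded degree, each involving a bounded number of guards.

For candidates, each sign is that of a sum of boundedly many terms $a2^{-e}$, with integers $a,e$ given in binary. Drop zero terms and sort by exponent. If the two smallest exponents differ by more than the total bit length of the coefficients, the first term determines the sign. Otherwise, merge the first two terms and repeat. This takes polynomial time.

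Next, we bound the exponents. Let $k=\mathrm{opt}(P)\le n$. Consider all tuples of $k$ points $g$ and a real number $\mu$ such that the points guard $P$, and each value $h(g)$ is zero or satisfies $\mu h(g)^2\ge1$. This nonempty set is described by polynomially many polynomials of bounded degree and polynomial bit length, in $2k+1$ variables. Such a set contains a point of norm at most $2^{2^{\mathrm{poly}}}$ [3]. So some optimal guard set admits $m\ge2^{-2^{\mathrm{poly}}}$.

Keep its guards at vertices of $\mathcal A$, and replace every other guard by the two candidates of Lemma 7. The exponents have polynomially many bits. By Lemma 6, the new guards see a dense subset of $P$, and hence all of $P$.

Finally, express the verification circuit by linear constraints on binary variables, and minimize the number of guards. ∎

## 3 Gap Amplification

In this section, we turn the small gap of Theorem 5 into a system in which every noticeable fraction of the variables is contradictory. The system depends on a small parameter $\delta>0$.

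**Lemma 8 (Amplification).** *Fix $\varepsilon>0$. From an ETR-INV instance, one can compute in polynomial time variables $V=V_1\,\dot\cup\cdots\dot\cup\,V_r$, partitioned into layers, and constraints*
$$(y+\alpha)(b+j)\ \ge\ (z+\alpha')(b+j'). \tag{1}$$
*The variables have positive weights that sum to 1 and have a polynomially bounded common denominator. The following hold.*

1. *In (1), the variables $y\ne z$ lie in one layer and $b$ lies in a lower layer. Each unordered pair $\{y,z\}$ belongs to at most one constraint.*
2. *The numbers $j\ne j'$ are positive integers, $\alpha'>0$ is rational, and $\alpha$ is a rational polynomial in $\delta$ with $\alpha(0)j=\alpha'j'$. These data come from a finite set that depends only on $\varepsilon$.*
3. *If the instance is satisfiable, then for small $\delta$ the system has a solution with all values $O(\delta)$.*
4. *For a no-instance, let $S\subseteq V$ have weight at least $\varepsilon$. Then every assignment $v:S\to(-1,1)$ violates a constraint with $y,z,b\in S$.*

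Any dense part of a higher layer will verify polynomial inequalities on lower layers. The use of many layers of equal weight is borrowed from multilayered PCPs [6]. Integer boxes also underlie Stade's assignment tester [15].

### 3.1 Description

Put $r=\lceil4/\varepsilon\rceil$, $\beta=\varepsilon/4$, $t=\lceil24/(\beta^2\gamma)\rceil$ and $K=\lceil12/\beta^{64}\rceil$. The multidimensional Szemerédi theorem [10] gives an integer $M\ge2/\beta$ with the following property. Every subset of $[M]^{63}$ of density at least $\beta^{64}/2$ contains
$$a+\lambda\{0,\ e_1,\ e_1+e_2,\ \dots,\ e_1+\dots+e_{63}\}$$
for some $a$ and some integer $\lambda\ge1$, where the $e_i$ are the unit vectors.

Give every ETR-INV constraint three variable positions, repeating a variable if needed. Each constraint is then a conjunction of eight inequalities: two for the equation and six for the ranges. Let $\pi$ be the distribution of the variable at a random position of a random constraint.

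We build the layers in order. With each layer $i$ we define a random *check* and, in Section 3.2, a constant $u_i$. A check is a polynomial $\Phi$ in six *slots*, affine in each slot. Each slot points to a variable of $V_i$.

**Addresses.** A random *address* of layer $i$ consists of independent samples $x_1,\dots,x_t$ from $\pi$ and, for each $l<i$, of $u_l$ independent checks of layer $l$. Each address receives a *cloud* of variables, which we now describe.

Introduce indeterminates $X_1,\dots,X_t$, and an indeterminate $B_s$ for each slot $s$ of the checks in the address. A *sheet* $J$ assigns a number $J_s\in[K]$ to each slot. Put $\mu_J=\prod_s(B_s+J_s)$.

**Generators.** We define formal generators, each carrying a polynomial.

- For each $p\in[t]$ and each sheet $J$, there is a generator $e_{p,J}$ with polynomial $X_p\mu_J$.
- A *tour* consists of a check $\Phi$ of the address and a cube $Q$ of 64 sheets. The cube allows two values in each slot of $\Phi$ and one value in every other slot. Order it as $J^0,\dots,J^{63},J^{64}=J^0$, so that consecutive sheets differ in one slot.

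  For $J\in Q$, write $\mu_J=\nu_J\mu_Q$, where $\nu_J$ is the product over the slots of $\Phi$. The 64 polynomials $\nu_J$ form a basis of the polynomials that are affine in each of these slots. So we can write
  $$\Phi=\sum_{i=1}^{64}c_i\,\nu_{J^{i-1}} .$$
  The tour has its own generators $e_1,\dots,e_{63}$, where $e_i$ carries $c_i\mu_{J^{i-1}}$. We set $e_{64}=-(e_1+\dots+e_{63})$.

By linearity, every integer combination $a$ of generators carries a polynomial $R_a$. In particular,
$$R_{e_{64}}=c_{64}\mu_{J^{63}}-\Phi\mu_Q. \tag{2}$$

**Clouds.** The cloud consists of all pairs $y=(J,a)$, where $J$ is a sheet and all coefficients of $a$ lie in $[M]$. Put $F_y=(\Gamma+R_a)/\mu_J$. Let $f_y$ be the value of $F_y$ when $\delta$ and all indeterminates are zero. The constant $\Gamma$ is chosen so large that all $f_y$ are positive.

All clouds of a layer have the same size. The weight of $y$ is the probability of its address, divided by $r$ times this size.

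**Constraints.** Take a tour, a step $i\in[64]$ and an integer $\lambda\ge1$. Let $y=(J^{i-1},a)$ and $z=(J^i,a+\lambda e_i)$ both lie in the cloud. Their sheets differ in one slot, where they have the values $j$ and $j'$, respectively. Let $b$ be the variable to which this slot points. We add the constraint
$$(y+f_y+\lambda c_i)(b+j)\ \ge\ (z+f_z)(b+j'). \tag{3}$$

**Checks.** A *reader* for $p\in[t]$ is a pair $(J,a)$, $(J,a+\lambda e_{p,J})$ in a cloud, with $\lambda\geq1$. If these two variables have values $B$ and $B'$, the reader *decodes* to $(B'-B)/(\lambda\delta)$.

To draw a check of the current layer, choose uniformly an ETR-INV constraint, one of its eight inequalities, and $p\in[t]$. For each distinct variable $x$ of the constraint, independently draw an address conditioned on $x_p=x$, and a uniform reader for $p$ in its cloud.

Give each of the three positions two slots, pointing to the reader of its variable. Substitute the decoded values into the inequality, multiply by $\delta^2$, and write the result as $\Phi\ge0$. The coefficients of $\Phi$ are polynomials in $\delta$, and its constant term vanishes at $\delta=0$.

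### 3.2 Correctness

*Proof of Lemma 8.* An address results from a bounded number of uniform choices, each from a range of polynomial size. Clouds have bounded size. This gives the running time and the claim on the weights.

The vectors $e_i$ of all tours are pairwise non-parallel. So the pair $\{y,z\}$ determines its constraint, which proves property 1.

In (3), substitute $y=F_y-f_y$, $z=F_z-f_z$ and $b=B_s$, where $s$ is the slot that changes. The left side minus the right side becomes
$$0\quad\text{for } i\le63,\qquad\qquad \frac{\lambda\,\Phi\,\mu_Q\,(B_s+j)}{\mu_{J^{63}}}\quad\text{for } i=64, \tag{4}$$
where we used (2). Both expressions vanish when $\delta$ and all indeterminates are zero. This proves property 2.

**Completeness.** Let $w$ satisfy the instance. Proceed through the layers and give $y$ the value $F_y-f_y$. Here $X_p=\delta w(x_p)$, and $B_s$ is the value of the variable to which $s$ points. Inductively, all values are $O(\delta)$. Every reader for $p$ decodes to $w(x_p)$, so every check is nonnegative. By (4), all constraints hold. This proves property 3.

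**Soundness.** Let $S$ and $v$ be as in property 4. Call a cloud, and its address, *dense* if at least a $\beta$-fraction of the cloud lies in $S$. Call a layer *dense* if a random address of it is dense with probability at least $\beta$.

A layer that is not dense has at most an $\varepsilon/2$-fraction of its weight in $S$. Since $1/r+\varepsilon/2<\varepsilon$, at least two layers are dense. A check *fails* if all its slots point into $S$ and $\Phi(v)<0$.

**Claim 1.** *A random check of a dense layer $i$ fails with probability at least some $\theta_i>0$ that depends only on $\varepsilon$ and $u_1,\dots,u_{i-1}$.*

*Proof of Claim 1.* Let $\mathcal D$ be the event that the address is dense. The samples $x_p$ are independent, so the variances of the random variables $\Pr[\mathcal D\mid x_p]$ sum to at most 1. Fix $p$ for which this variance is at most $1/t$.

Call $x$ *good* if $\Pr[\mathcal D\mid x_p=x]\ge\beta/2$. By Chebyshev's inequality, the other variables have $\pi$-measure at most $4/(\beta^2t)\le\gamma/6$. So at most a $\gamma/2$-fraction of the constraints contains a variable that is not good.

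Since $\beta M\ge2$, every dense cloud has a reader for $p$ inside $S$. Fix one in each dense cloud. For every good $x$, independently draw an address conditioned on $\mathcal D$ and $x_p=x$, and assign to $x$ the value decoded by its fixed reader. Assign 1 to the other variables. Every outcome violates a $\gamma$-fraction of the constraints. So with probability at least $\gamma/2$, a random constraint has only good variables and is violated.

Let $R$ be the number of readers for $p$ in a cloud. A random check selects this $p$, dense addresses, their fixed readers and a violated inequality with probability at least
$$\theta_i=\frac{\gamma}{2}\cdot\frac1{8t}\cdot\Big(\frac{\beta}{2R}\Big)^3.$$
In that case it fails. ∎

We choose $u_i$ so that $(1-\theta_i)^{u_i}<\beta$. Take two dense layers. A random address of the higher one contains no failing check of the lower one with probability less than $\beta$. Hence some dense address contains a failing check. The next claim completes the proof.

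**Claim 2.** *If $v$ satisfies all constraints inside $S$, then no dense address contains a failing check.*

*Proof of Claim 2.* Let $\Phi$ be a check of a dense address, with all slots pointing into $S$. Fix the sheet values in the other slots so that $S$ still has density at least $\beta$.

Choose two independent uniform values for each of the six slots of $\Phi$, and a uniform $a$. Apply the Cauchy–Schwarz inequality once per slot. It shows that all 64 resulting pairs $(J,a)$ lie in $S$ with probability at least $\beta^{64}$. The two values coincide in some slot with probability at most $6/K\le\beta^{64}/2$. So there is a tour with cube $Q$ for which
$$\{a:\ (J,a)\in S\text{ for all }J\in Q\}$$
has density at least $\beta^{64}/2$.

Fix the coefficients of all generators outside this tour, preserving that density. By the choice of $M$, there are $y_i=(J^i,a_i)\in S$ with $a_i=a_{i-1}+\lambda e_i$ for $i\in[64]$, and $y_{64}=y_0$.

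Put $\phi_i=(v(y_i)+f_{y_i})\,\nu_{J^i}(v)$. All factors of $\nu_J(v)$ are positive. Multiplying (3) by the five factors that do not change gives
$$\phi_{i-1}+\lambda c_i\,\nu_{J^{i-1}}(v)\ge\phi_i .$$
Summing over $i\in[64]$ yields $\lambda\Phi(v)\ge0$. ∎

This finishes the proof of Lemma 8. ∎

## 4 Polygons with Holes

In this section, we prove Theorem 2. Apply Lemma 8 with $\varepsilon/2$, and let $w_0$ be the smallest weight. Let $N>16/(\varepsilon w_0)^3$ be a polynomially bounded multiple of the common denominator.

A variable of layer $i$ and weight $w$ gets $wN$ *copies*. Each copy has a *base* $(o,i)$, with an offset $o$ to be chosen later. A guard at $(o+v,i)$ represents the value $v$. We build one gadget for every constraint (1) and every choice of copies of its three variables.

### 4.1 The gadget

Let the bases be $(o_y,h)$, $(o_z,h)$ and $(o_b,h')$. Put
$$Y=(o_y-\alpha,h),\quad Z=(o_z-\alpha',h),\quad B'=(o_b-j',h'),\quad B=(o_b-j,h').$$
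The *center* $C$ of the gadget is the center of the homothety that maps $Y$ to $B'$ and $Z$ to $B$. Let $\kappa$ be its ratio, and put $\chi=\kappa\alpha/j'$.

The gadget is *nondegenerate* if, at $\delta=0$, the points $Y$, $Z$ and the bases of $y$, $z$ are distinct, and $\kappa,\chi\ne1$. Its three *sight lines* join $C$ to the bases. They are not horizontal.

The gadget consists of three small triangular holes, whose scale is a parameter $\theta$ with the sign of $1-\chi$. A point is *hidden* from a guard if the segment between them meets the interior of a hole.

**Lemma 9 (Gadget).** *For a nondegenerate gadget there is $\rho_0>0$ with the following property. If $0<|\theta|,\delta\le\rho_0$, one can place three disjoint triangles within distance $|\theta|/\rho_0$ of $C$ such that, for all values $y,z,b\in[-\rho_0,\rho_0]$:*

*(a) If (1) holds, no point outside the interiors of the triangles is hidden from all three guards.*

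*(b) If (1) fails, some point outside the triangles and within $|\theta|/\rho_0$ of $C$ is hidden from all three guards.*

*Proof.* Use coordinates $(\xi,\zeta)$ with origin $C$, scaling the vertical axis so that $Y=(q,1)$ and $Z=(p,1)$. Then $B'=\kappa Y$, $B=\kappa Z$ and $\kappa(p-q)=j'-j$. The guards stand at
$$(q+\alpha+y,\,1),\qquad(p+\alpha'+z,\,1),\qquad(\kappa q+j'+b,\,\kappa).$$
Their *pivots* are $A_y=\theta Y$, $A_z=\theta Z$ and $A_b=0$. The line through guard $i$ and its pivot is the zero set of $G_i$, where
$$\begin{aligned}
G_y&=\xi-q\zeta-(y+\alpha)\tfrac{\zeta-\theta}{1-\theta},\\
G_z&=-\Big(\xi-p\zeta-(z+\alpha')\tfrac{\zeta-\theta}{1-\theta}\Big),\\
G_b&=\operatorname{sgn}(j'-j)\Big(\xi-q\zeta-(b+j')\tfrac{\zeta}{\kappa}\Big).
\end{aligned}$$
Let $\Delta$ be the left side of (1) minus the right side. Expanding gives
$$(b+j)\,G_y+(b+j')\,G_z+|j'-j|\,G_b=\Delta\cdot\frac{\theta-\zeta}{1-\theta}. \tag{5}$$

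At $y=z=b=\delta=0$, the three lines meet in a point $O$ of height $\zeta_O=-\chi\sigma$, where $\sigma=\theta/(1-\chi-\theta)>0$. We have $\theta-\zeta_O=(1-\theta)\sigma>0$ and $\kappa\zeta_O<0$. So each pivot lies strictly between $O$ and its guard. Moreover, near $O$ the right side of (5) has the sign of $\Delta$.

**The limit configuration.** Magnify by $1/|\theta|$ about $O$, and let $\theta,\delta,y,z,b$ tend to zero. The guards recede in directions $r_y,r_z,r_b$, which are parallel to
$$(q+\alpha,1),\qquad(p+\alpha',1),\qquad(q+j'/\kappa,1)=(p+j/\kappa,1).$$
The pivots converge to points $d_ir_i$ with $d_i>0$. By nondegeneracy and $\alpha j=\alpha'j'$, the three directions are pairwise non-parallel. None is parallel to a side of the pivot triangle, as these sides have directions $(1,0)$, $(q,1)$ and $(p,1)$.

**The triangles.** The vectors that have a positive inner product with $r_y$ or $r_z$ fill an open angle larger than $\pi$. So there is a triangle $T_i$ all of whose outer edge normals lie in this angle, and on which the limit of $G_i$ is maximal at a unique vertex. In the magnified picture, place a copy of $T_i$, scaled by a small factor $s$, with that vertex at $A_i$. We take $\rho_0\ll s$. Then the rest of this triangle lies in $\{G_i<0\}$.

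**Proof of (a).** Suppose that for arbitrarily small $s$, some point $u$ is hidden from each guard $i$ by the triangle at some pivot $A_{m(i)}$. We may assume that the map $m$ is fixed. The points $u$ stay bounded, because the directions $r_i$ are not parallel. So they accumulate at a common point of the three rays
$$d_{m(i)}r_{m(i)}-\mathbb R_{\ge0}\,r_i .$$
We exclude each possibility for $m$.

- *$m$ is constant.* The point $u$ lies on the closed outer side of some edge of that triangle. Guard $y$ or guard $z$ lies on the same side, so this triangle does not hide $u$ from that guard.
- *$m$ takes exactly two values.* Two rays start at the same pivot and meet only there. The third ray then joins two pivots, so it is parallel to a side of the pivot triangle.
- *$m$ swaps $i$ and $l$.* A common point of their two rays makes $r_i$ and $r_l$ parallel.
- *$m$ is a 3-cycle.* Equating the rays in pairs shows that each $r_i$ lies in the cone spanned by the other two. This is impossible for pairwise non-parallel vectors.
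- *$m$ is the identity.* Then $u$ is near $O$, and $G_i(u)<0$ for all $i$. This contradicts (5), since $\Delta\ge0$.

**Proof of (b).** The lines $G_y=0$ and $G_z=0$ meet near $O$. By (5), $G_b<0$ at this point. So there is a point $u$ close to it where all three functions are negative, with absolute values $\ll s$. The segment from guard $i$ to $u$ cuts off the corner $A_i$ of its triangle. ∎

### 4.2 Building the polygon

**Lemma 10.** *One can choose integer offsets in polynomial time so that, at $\delta=0$, the bases are distinct, all gadgets are nondegenerate, and no sight line contains a base other than its own or the center of another gadget.*

*Proof.* There are polynomially many conditions. Each asks that a polynomial of bounded degree in the offsets is nonzero. If none of these polynomials vanishes identically, we can fix the offsets one at a time, avoiding polynomially many values each time. This is clear for all conditions but the last one.

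Consider the center $C$ of one gadget and a sight line of another. By property 1 of Lemma 8, the two gadgets share at most two bases.

If they share at most one, two offsets of the first gadget vary freely. Then $C$ ranges over an open set, while the sight line stays fixed.

If they share two, vary the remaining offset of the first gadget. Then $C$ moves along a horizontal line, the line $YB'$ or the line $ZB$. This line contains neither shared base. For generic offsets, it also misses the third base of the second gadget. So it is not a sight line of the second gadget. ∎

Choose a *hub* at height 0 such that no line from the hub to a base contains another base or a center, and no sight line contains the hub. Choose parameters $\rho_0\gg\rho\gg\omega\gg|\theta|\gg\delta$, and let $W=[-\omega,\omega]^2$. The polygon $P$ is the union of the following convex pieces, minus the interiors of all triangles of Lemma 9.

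- **Corridors.** For each gadget and each of its bases, take the Minkowski sum of $W$ and the segment from $C$ to the base. The three corridors of a gadget share the *room* $C+W$.
- **Links.** For each base, take the sum of $W$ and the segment from the hub to the base.
- **Pockets.** For each base, take the rectangles $[-\rho,\frac\omega2]\times[0,\frac\omega2]$ and $[-\frac\omega2,\rho]\times[-\frac\omega2,0]$, translated to the base.

The links make $P$ connected. Its boundary does not touch itself. Indeed, near a corner of a corridor or link, all pieces present contain a common square. The corners of a pocket are interior to $P$ or far from all other pieces. Where only edges meet, the complement of $P$ is locally convex. Thus $P$ is a polygon with holes.

The *box* of a base is the square of side $4\rho$ centered at it. The boxes are disjoint.

### 4.3 Correctness

*Proof of Theorem 2.*

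**Completeness.** Suppose that the instance is satisfiable. Place one guard per copy, according to the solution in Lemma 8. Each guard sees its link and its pockets, since these are convex and contain no triangle.

Let $u\in P$ lie in a corridor and be hidden from the guard of that corridor. Let $d$ be the vector from $C$ to the base. As $u$ lies behind a triangle, $u-C=e-\lambda d$ for some $e\in W$ and $\lambda\ge0$. As $u$ lies in the corridor, $e-\lambda'd\in W$ for some $\lambda'\ge\lambda$. By convexity, $u$ lies in the room. The room belongs to all three corridors, so one of the three guards sees $u$ by Lemma 9(a). Hence $\mathrm{opt}(P)\le N$.

**Soundness.** Suppose that a no-instance yields a guard set of size at most $(2-\varepsilon)N$.

Consider the pocket corner at $(-\rho,0)$, relative to a base. It sees only points at or above the height of the base. A ray from this corner can leave the pocket only close to the base, and then has slope at most $\omega/\rho$. Corridors and links are not horizontal, so such a ray hits the boundary inside the box. Symmetrically, the corner $(\rho,0)$ sees only points of the box at or below the height of the base.

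Thus every box contains a guard, and at least $\varepsilon N$ boxes contain exactly one. Call their copies *single*. The guard of a single copy lies at the height of its base, so it represents a value in $[-2\rho,2\rho]$.

A segment in $P$ that starts in a room either stays close to it, or follows one of its three corridors for a distance independent of $\omega$. So a room is visible only from points within some distance $\omega'\ll\rho$ of its sight lines.

A guard *spoils* a gadget if it lies within $\omega'$ of one of its sight lines, but outside the box of the base on that line. The sight lines through a base are distinct. So a guard spoils at most one gadget per base, and at most $2N^2$ gadgets are spoiled in total. By Lemma 9(b), an unspoiled gadget on three single copies has its constraint satisfied.

Let $S$ be the set of variables for which at least an $\varepsilon/2$-fraction of the copies is single. Its weight is at least $\varepsilon/2$. For every variable in $S$, choose a single copy uniformly and independently. The expected number of spoiled gadgets on the chosen copies is at most
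$$2N^2\Big(\frac{2}{\varepsilon w_0N}\Big)^3<1 .$$
So for some choice there is none. The values of these copies satisfy all constraints inside $S$, contradicting property 4 of Lemma 8. ∎

## 5 Simple Polygons

In this section, we prove Theorems 3 and 4. Guard segments and nooks go back to [1, 2], and the use of a freely moving guard for addition appears in [14]. We need versions that tolerate many additional guards.

### 5.1 Spikes and nooks

The polygon is a wide rectangle between the heights 0 and 1, with small pockets attached. It contains $N$ bases at distinct heights. For points $(A,1)$ on the top wall and $(A,0)$ on the bottom wall, put
$$f_{(A,1)}(\xi,\zeta)=\frac{\xi-A}{1-\zeta},\qquad f_{(A,0)}(\xi,\zeta)=\frac{\xi-A}{\zeta}.$$
For a guard $g$ with base $p$, let $\varphi_a(g)=f_a(g)-f_a(p)$.

Each constraint is attached to a line through its bases. These lines contain no other base and meet the walls in distinct points. Fix small disjoint boxes around the bases, and then a much smaller $\omega$. All pockets are so thin that the points used below are visible only from within distance $\omega$ of their line.

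**Spikes.** A *spike* is a thin triangle at one end of a line $\ell$ through a base. One of its edges lies on a prescribed parallel to $\ell$, at distance $O(\delta)$ from $\ell$. The apex is visible only from one closed side of this parallel. A guard near the base and on that side sees the whole spike. Two spikes at opposite ends of $\ell$ confine a guard to $\ell$.

**Nooks.** Let $p,p'$ be two bases. Choose a point $c$ just outside the top or bottom wall, close to the line $pp'$ but not on it. The segments $cp$ and $cp'$ cross the wall in points $a$ and $a'$. Suppose that $a$ is left of $a'$. The *nook* is the convex quadrilateral spanned by $a$, $a'$ and a very short *back edge* at $c$.

Guards $g,g'$ near $p,p'$ see exactly the parts of the nook to the right of the line $ga$ and to the left of the line $g'a'$, respectively. So they see the nook if these parts meet on the back edge. Otherwise they miss a point of that edge.

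The line of the back edge defines a projective map from lines through $a$ to lines through $a'$. This map fixes the wall, so it is affine in the coordinates $f_a$ and $f_{a'}$. If the back edge passes through $c$ and its direction has coordinate $s_0$, the map has slope
$$\frac{f_{a'}(p')-s_0}{f_a(p)-s_0}.$$
As the direction ranges over those outside the angle $pcp'$, this slope takes every positive value. Translating the back edge adds a constant. Thus, for any $\alpha>0$ and $\beta=O(\delta)$, the nook can express
$$\alpha\,\varphi_a(g)+\beta\ \ge\ \varphi_{a'}(g').$$
Choosing $c$ on the other side of $pp'$ gives a nook that is disjoint from the first and expresses an inequality in the opposite direction.

**Anchors.** Each base gets $2N+2$ further lines, each with a spike whose apex sees a small neighborhood of the base. These *anchors* are much thinner than all other pockets. Finally, $\delta$ is chosen smaller still.

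A guard *spoils* a constraint line if it lies outside all boxes and within $\omega$ of the line.

**Lemma 11.** *Guards within $O(\delta)$ of their bases that satisfy all constraints see the polygon. Conversely, a guard set of size at most $2N$ has a guard in every box. It satisfies every constraint whose line is unspoiled and whose boxes contain exactly one guard each.*

*Proof.* The first statement follows from the construction. For the second, a guard outside a box sees the apex of at most one anchor of that box. So at least two of these apices are seen only from inside the box. If the box contains just one guard, this guard sees both and is therefore very close to the base. The descriptions of spikes and nooks now apply, since no other guard is near an unspoiled line. ∎

### 5.2 Irrational guards

*Proof of Theorem 3.* Choose bases $p_i$ at heights $h_i$ in general position. Then every point that is not a base lies on at most two lines $p_ip_j$.

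Confine guard $i$ to a line $\ell_i$ through $p_i$ with slope $m_i$. The slopes are so small that the lines $\ell_i$ are disjoint within the rectangle. We also require the numbers $c_i=m_i/(h_i(1-h_i))$ to be distinct.

For the position $p_i+\tau(1,m_i)$, put $t_i=\tau/(1-m_i\tau/(1-h_i))$. A direct calculation shows that $\varphi_a$ is a positive multiple of $t_i$ for $a$ on the top wall. For $a$ on the bottom wall, it is a positive multiple of $t_i/(1+c_it_i)$. Let $\delta$ be rational and define
$$E_i(t)=(1-2c_i^2\delta^2)\frac{t}{1+c_it}+2c_i\delta^2=t+\frac{c_i(2\delta^2-t^2)}{1+c_it}.$$
For every pair $i\neq j$, two nooks on the top wall express $t_i=t_j$. Two nooks on the bottom wall express $E_i(t_i)=E_j(t_j)$. Since $c_i\ne c_j$, these equations hold exactly if $t_i=t_j=\pm\sqrt2\,\delta$. By Lemma 11, $\mathrm{opt}=N$.

Now consider a rational guard set of size $N+E\le2N$. Call $i$ *good* if its box contains exactly one guard and $\ell_i$ is unspoiled. Each additional guard affects at most one index, so at least $N-E$ indices are good.

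A good index has a rational value $t_i$. Hence the line $p_ip_j$ is spoiled for every pair of good indices. A guard spoils at most two such lines, so $\binom{N-E}{2}\le2E$. Thus $E\ge N-O(\sqrt N)$. Theorem 1 gives the matching upper bound on the ratio. ∎

### 5.3 Hardness

*Proof of Theorem 4.* Take an ETR-INV instance with $m$ constraints, and scale all its variables by $\delta$. We use four kinds of *elementary* constraints:
$$u=v,\qquad u+v=w,\qquad (1+u)(1+v)=1,\qquad c\le u\le c'\ \text{ with } c,c'=O(\delta).$$
They express constants of size $O(\delta)$, negation, halving and the map $\iota(u)=1/(1+u)-1$. They also express squaring, because
$$\iota\big(\tfrac12(\iota(u)+\iota(-u))\big)=-u^2 .$$
The constraint $xy=1$ becomes $(u+v)^2-(u-v)^2=4\delta^2$. So every original constraint, including its ranges, becomes a *block* of $O(1)$ elementary constraints. All values in a solution are $O(\delta)$.

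Give each block its own copies of the original variables. As in [13], join the copies of each original variable by equations along a bounded-degree graph with edge expansion at least 1. Every occurrence of a variable in a block gets its own guard, tied to the other occurrences in the block by equations. This guard is confined to a horizontal line, and its displacement is its value.

Equations are expressed by two nooks, and ranges by two spikes. The other two kinds of constraints need additional guards.

**Addition.** Take a free guard whose lines to the bases of $u$, $w$, $v$ meet the top wall in this order. Let $a_1,a_2,a_3$ be its corners of the three corresponding nooks. Then $\varphi_{a_2}=\lambda\varphi_{a_1}+(1-\lambda)\varphi_{a_3}$ for some $\lambda\in(0,1)$. Let the nooks express
$$\lambda\varphi_{a_1}\le u,\qquad(1-\lambda)\varphi_{a_3}\le v,\qquad\varphi_{a_2}\ge w .$$
These inequalities imply $u+v\ge w$. They can be met with equality if $u+v=w$. A second free guard gives $u+v\le w$.

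**Inversion.** Confine a guard to a vertical line. Place the base of $u$ to its upper left and the base of $v$ to its lower left. Parametrize its height $\zeta$ by $\frac{\zeta}{1-\zeta}=(1+s)\frac{\zeta_0}{1-\zeta_0}$, where $\zeta_0$ is the height of its base. Then $\varphi_a$ is a positive multiple of $s$ at the top wall, and of $\iota(s)$ at the bottom wall. Nooks express $s=u$ and $\iota(s)=v$.

These conditions on the bases are open, so we can put the bases in general position. Then every point that is not a base lies on $O(1)$ constraint lines. There are $N=O(m)$ bases, each involved in $O(1)$ constraints. If the instance is satisfiable, then $\mathrm{opt}\le N$ by Lemma 11.

Conversely, take a guard set of size $N+E\le2N$. By Lemma 11, all but $O(E)$ blocks and expander equations are satisfied by guards that are alone in their boxes. Delete the exceptional equations. By expansion, only $O(E)$ copies lie outside the largest remaining component of their variable.

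If this largest component contains a copy from a satisfied block, give the original variable the value of that copy divided by $\delta$. Otherwise give it the value 1. This assignment violates only $O(E)$ original constraints. For a no-instance, it follows that $E=\Omega(\gamma m)=\Omega(N)$. ∎
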